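# Finite-time blow-up for the Kuramoto–Sivashinsky equation in dimensions $d\ge16$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kuramoto–Sivashinsky equation on a torus of any period and any dimension $d\ge 16$ has real smooth solutions that blow up in finite time. For $16\le d\le45$ we construct infinitely many self-similar blow-up profiles. In these dimensions, on the torus or the whole space, every smooth datum can be made to blow up at a single point by a perturbation that is arbitrarily small in any given supercritical Sobolev norm. The proof uses no computer assistance. Dimensions $2\le d\le15$ remain open.

## 1. Introduction

The Kuramoto–Sivashinsky equation is
$$\partial_t\phi+\Delta^2\phi+\Delta\phi+\tfrac12|\nabla\phi|^2=0. \tag{1}$$
We consider it on $\Omega=\mathbb T^d_L=(\mathbb R/L\mathbb Z)^d$ or $\Omega=\mathbb R^d$. The gradient $u=\nabla\phi$ solves the vector form
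$$\partial_tu+(u\cdot\nabla)u+\Delta u+\Delta^2u=0. \tag{2}$$
A smooth datum with bounded derivatives has a unique local mild solution, which is smooth and persists as long as $\|\nabla\phi\|_\infty$ stays bounded. The basic question is whether it persists forever.

### Previous results

For $d=1$ all solutions are global [18]. For $d=2$, global existence is known on thin domains for restricted data [17, 12], and for small data when there is at most one growing mode in each direction [1, 2]. It is also known for modified equations, such as the reduced equation of Larios and Yamazaki [14] and the calmed equation of Enlow, Larios and Wu [10]. The calmed solutions converge to those of (2) before the possible blow-up time of the latter.

Blow-up has been proved after changing the problem. Bellout, Benachour and Titi [4] proved it for $\partial_t\phi+\Delta^2\phi=|\nabla\phi|^p$ on bounded domains with $p>2$, leaving $p=2$ open. Pokhozhaev [16] and Galaktionov, Mitidieri and Pohozaev [11] proved it for the Kuramoto–Sivashinsky equation with nonstandard boundary conditions. Those singularities are caused by the boundary and occur even for $d=1$; see [13].

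For (1) on the torus or the whole space, global regularity "in dimensions two and higher" is stated as open in [6]. It is still described as open in the 2026 paper [3], which proves nonlinear instability of the zero solution for $d=2$. To my knowledge it had not been decided in any dimension $d\ge2$.

### New results

**Theorem 1.** *Let $d\ge16$ and $L>0$. There is a real $\phi_0\in C^\infty(\mathbb T^d_L)$ whose solution of (1) blows up at a finite time $T$, with*
$$\|\phi(t)\|_\infty\asymp(T-t)^{-1/2},\qquad \|\nabla\phi(t)\|_\infty\asymp(T-t)^{-3/4}\qquad(t\uparrow T).$$
*In particular, global regularity fails for both (1) and (2).*

The singularity is asymptotically self-similar. The function $(-t)^{-1/2}\Phi(x/(-t)^{1/4})$ solves (1) without the term $\Delta\phi$ exactly when
$$\Delta^2\Phi+\tfrac14y\cdot\nabla\Phi+\tfrac12\Phi+\tfrac12|\nabla\Phi|^2=0. \tag{3}$$

**Theorem 2.** *Let $16\le d\le45$. Equation (3) has a sequence of real smooth radial solutions $\Phi_n$ on $\mathbb R^d$ with $\Phi_n(0)\to-\infty$ and*
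$$|\nabla^j\Phi_n(y)|\le C_{n,j}(1+|y|)^{-2-j}\qquad(j\ge0). \tag{4}$$

**Theorem 3.** *Let $16\le d\le45$, let $\Omega=\mathbb T^d_L$ or $\mathbb R^d$, and let $\Phi$ be any of these profiles. Let $\psi$ be a real smooth function on $\Omega$, bounded with all its derivatives. Fix $0\le\sigma<d/2-2$ and $\epsilon>0$.*

*There are $\gamma\in(0,\frac12)$ and a smooth cutoff $\chi$, equal to $1$ near $0$, with the following property. For every sufficiently small $T>0$ there is a real $f\in C_c^\infty(\{|x|<\epsilon\})$ with $\|f\|_{H^\sigma}<\epsilon$ such that the solution of (1) with datum $\psi+f$ exists on $[0,T)$ and satisfies*
$$\Big|\nabla^j\Big(\phi(x,t)-\chi(x)\ell^{-2}\Phi(x/\ell)\Big)\Big|\le C\big(1+(|x|+\ell)^{-\gamma-j}\big),\qquad j=0,1,$$
*where $\ell=(T-t)^{1/4}$. Thus $\phi$ blows up at time $T$, at the origin only.*

The exponent $d/2-2$ is the critical one for the scaling behind (3). Theorem 1 follows from Theorem 3 on $\mathbb T_L^{16}$ by making the solution independent of the remaining $d-16$ variables.

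**What is not proved.** We do not settle $2\le d\le15$, and in particular not the physical case $d=2$. We do not claim that the blow-up is stable. The results do show that any proof of global regularity in low dimensions must use the dimension.

### Method and credit

Equation (3) has the singular solution $-4(d-4)(d-6)|y|^{-2}$. The central step, in Section 3, shows that a smooth radial solution of $\Delta^2U+\frac12|\nabla U|^2=0$ spirals into this singular solution at infinity. No maximum principle is available, and we use an explicit Lyapunov function instead. Sections 4 and 5 match a concentrated copy of $U$ to a decaying solution of (3). Section 6 localizes the resulting profile and restores the term $\Delta\phi$.

Obtaining profiles from oscillation about a singular solution is an idea from the semilinear heat equation: see Troy [19], Budd and Qi [5], and especially Collot, Raphaël and Szeftel [8]. Section 6 uses an inner–outer decomposition in the spirit of [9]. It removes finitely many unstable modes without locating them, as in [15].

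We use two classical results.

* **Levinson's theorem** [7, Ch. 3, Thm. 8.1]. Suppose a constant matrix $\mathsf A$ has distinct eigenvalues $z$, with eigenvectors $e_z$, and $\mathsf R(t)$ is integrable near $+\infty$. Then $Y'=(\mathsf A+\mathsf R)Y$ has a basis of solutions $e^{zt}(e_z+o(1))$. The same holds at $-\infty$.
* **The Poincaré–Miranda theorem.** A continuous map $(F_1,F_2)$ on a rectangle has a zero if each $F_i$ has opposite signs on the two sides where the $i$-th coordinate is extremal.

## 2. The profile equation

In Sections 2–5 we assume $16\le d\le45$. Put
$$m=d-5,\qquad a=2m-4,\qquad b=m^2-8m-1,\qquad K=4(m^2-1),$$
$$P_0(z)=(z-4)(z+d-4)(z+d-6)=z^3+az^2+bz-K,\qquad P=P_0+2K.$$
The ratio
$$k=\frac{ab}{K}=\frac{m-2}{2}\Big(1-\frac{8m}{m^2-1}\Big)$$
increases with $m$. It equals $6/5$ for $d=16$ and exceeds $8/5$ for $d\ge17$.

For radial $\Phi$, set $r=e^\tau$, $D=d/d\tau$, $X=-r^2\Phi$ and $W=r^3\Phi_r$. Then $\Delta\Phi=r^{-4}(D+d-4)W$ and $\Delta^2\Phi=r^{-6}P_0(D)W$. So (3) becomes
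$$DX=2X-W,\qquad P_0(D)W+\tfrac12W^2=\tfrac14e^{4\tau}(2X-W). \tag{5}$$
The singular solution is $(X,W)=(K,2K)$. With $Z=X-K$ we have $W-2K=(2-D)Z$, and (5) is equivalent to
$$(D-2)P(D)Z+\tfrac14e^{4\tau}DZ=\tfrac12\big((D-2)Z\big)^2. \tag{6}$$
We write $Jf=(f,f',f'')$ and $e_z=(1,z,z^2)$.

**Lemma 4.** *The roots of $P$ are $-\kappa$, $\lambda=-\mu+i\omega$ and $\bar\lambda$, where $\kappa>d-4$, $\omega>0$ and $0<\mu<\kappa$.*

*Proof.* On $[4-d,6-d]$ and on $[4,\infty)$ we have $P_0\ge0$. On $[6-d,4]$,
$$P_0(z)\ge-(4-z)(z+m)^2\ge-\tfrac4{27}(m+4)^3>-2K.$$
The last inequality says that $(m+4)^3/(m^2-1)<54$. This quotient increases for $m\ge9$ and equals $85184/1599<54$ at $m=40$. Hence $P>0$ on $[4-d,\infty)$.

Since $P'>0$ on $(-\infty,4-d]$, there is exactly one real root $-\kappa$. It is simple, and $\kappa>d-4$. Finally $P(-a)=K-ab<0$, so $\kappa<a$. The sum of the roots gives $0<2\mu=a-\kappa<d-10<\kappa$. ∎

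## 3. A steady state that spirals into the singular solution

Radial solutions of $\Delta^2U+\frac12|\nabla U|^2=0$ correspond, through $Q=r^3U_r$, to solutions of
$$P_0(D)Q+\tfrac12Q^2=0. \tag{7}$$
The roots of $P_0$ are $4$, $4-d$ and $6-d$. By the unstable manifold theorem, (7) has a solution with $JQ(t)=e^{4t}(e_4+o(1))$ as $t\to-\infty$.

**Proposition 5.** *The solution $Q$ is global, $0<Q<3K$, and $JQ(t)\to(2K,0,0)$ as $t\to+\infty$.*

*Proof.* Write $Q(t)=Kx(at)$, and put $A=K/a^3$ and $B=b/a^2$, so that $B/A=k$. Then
$$x'''+x''+Bx'+Ag(x)=0,\qquad g(x)=\tfrac12x^2-x.$$
Let $G(x)=\frac16x^3-\frac12x^2$, $p=x'$, $q=x''$, $s=p+q$ and $y=x-2$. Then
$$s'=-Bp-Ag,\qquad g=y+\tfrac12y^2,\qquad G=-\tfrac23+\tfrac12y^2+\tfrac16y^3.$$
The constant $A=(m^2-1)/(2(m-2)^3)$ decreases with $m$. We set $\alpha=5/6$ and choose $\beta$ as follows.

| | $A$ | $B$ | $k$ | $\beta$ |
|---|---|---|---|---|
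| $d=16$ | $20/243$ | $8/81$ | $6/5$ | $3/40$ |
| $d\ge17$ | $\le143/2000$ | $<1/4$ | $>8/5$ | $1/8$ |

Let $(-\infty,t_*)$ be the maximal interval on which
$$0<x<3,\qquad p>-\tfrac9{20}. \tag{8}$$
On this interval $-\frac12\le g\le\frac32$. We show that $t_*=\infty$.

*Step 1: bounds on $p$ and $s$.* Since $0<B<1/4$, we can write $z^2+z+B=(z+\nu_1)(z+\nu_2)$ with $\nu_i>0$. Let
$$R_if(t)=\int_0^\infty e^{-\nu_it'}f(t-t')\,dt'.$$
We have $p''+p'+Bp=-Ag$, with $p$ and $p'$ bounded at $-\infty$. Using $\nu_1+\nu_2=1$, we get
$$p=-AR_1R_2g,\qquad s=-A(R_2+\nu_2R_1R_2)g.$$
Both $R_1R_2$ and $R_2+\nu_2R_1R_2$ have positive kernels of mass $1/B$. As $k\ge6/5$,
$$-\tfrac54\le p,\,s\le\tfrac5{12}. \tag{9}$$
In particular, the solution stays bounded while (8) holds.

*Step 2: a Lyapunov function.* Define
$$V_0=AG+Agp+\tfrac12Bp^2+\tfrac12s^2,$$
$$V_1=\tfrac13s^3+Agp^2+\tfrac23Bp^3,\qquad V_2=AG+\tfrac12(s^2-q^2).$$
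Here $V_0$ is the classical Barbashin function for third-order equations. Differentiation gives
$$V_0'=A(1+y-k)p^2,\qquad V_2'=q^2-Bp^2,$$
$$V_1'=A(1+y-k)p^3-Agp^2-(Bp+Ag)q^2.$$
Thus $V=V_0+\alpha V_1-\beta V_2$ satisfies $V'=-AI_1p^2-I_2q^2$, where
$$I_1=(k-1-y)(1+\alpha p)+\alpha g-\beta k,\qquad I_2=\beta+\alpha(Bp+Ag).$$

By (8), $I_2\ge\beta-\frac56(\frac9{20}B+\frac12A)$. The subtracted term is less than $0.072$ for $d=16$ and less than $0.124$ for $d\ge17$. So $I_2\ge0.001$.

Put $u=1+\alpha p$. By (8) and (9), $u\in[\frac58,\frac{27}{20}]$. Minimizing over $y$ gives
$$I_1\ge\big[(k-1)u-\beta k\big]-\tfrac35\big(u-\tfrac56\big)^2.$$
The right side is concave in $u$ and increasing in $k$, so it suffices to check the two endpoints in $u$. There the subtracted term is less than $0.027$ and $0.161$, respectively. The bracket equals $0.035$ and $0.18$ for $(k,\beta)=(\frac65,\frac3{40})$. It equals $0.175$ and $0.61$ for $(k,\beta)=(\frac85,\frac18)$. So $I_1\ge0.008$.

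Hence $V'\le-c(p^2+q^2)$ with $c>0$. Since $V(-\infty)=0$ and $p>0$ near $-\infty$, we have $V<0$ on $(-\infty,t_*)$, and also at $t_*$ if $t_*$ is finite.

*Step 3: the orbit cannot exit.* Collecting terms,
$$V=A\big[(1-\beta)G+(p+\alpha p^2)g\big]+Bp^2\big(\tfrac12+\tfrac59p\big)+\tfrac\beta2q^2+s^2\big(\tfrac{1-\beta}2+\tfrac5{18}s\big).$$
By (8) and $\beta\le1/8$,
$$V\ge A\big[(1-\beta)G+(p+\alpha p^2)g\big]+H(s),\qquad H(s)=s^2\big(\tfrac7{16}+\tfrac5{18}s\big). \tag{10}$$
By (9), $H(s)\ge0$. Suppose $t_*<\infty$. At time $t_*$ one of three cases occurs.

* If $x=0$, then $G=g=0$, so $V\ge0$.
* If $x=3$, then $G=0$, $g>0$ and $p\ge0$, so $V\ge0$.
* If $p=-9/20$, then $q\le0$, so $s\in[-\frac54,-\frac9{20}]$. The only critical point of $H$ in this interval is a maximum, and evaluation at the endpoints gives $H(s)>0.063$. Since $G\le0$, the bracket in (10) is at least $\frac{37}{40}G-\frac9{32}g$. For $-2\le y\le0$ this is at least $-\frac{37}{60}$. For $0\le y\le1$ it is at least
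$$-\tfrac{37}{60}+\tfrac{37}{80}y^2-\tfrac{27}{64}y>-0.72.$$
Therefore $V>0.063-0.72\cdot\frac{20}{243}>0$.

Each case contradicts $V<0$, so $t_*=\infty$. By LaSalle's invariance principle, the limit set of the orbit consists of equilibria at which $V<0$. The only such equilibrium is $x=2$. ∎

**Lemma 6.** *After a translation of $Q$ in $t$, there is $\theta_0\in\mathbb R$ such that*
$$J(Q-2K)(t)=\operatorname{Re}\big(e^{i\theta_0}e^{\lambda t}e_\lambda\big)+o(e^{-\mu t})\qquad(t\to+\infty).$$

*Proof.* The function $y=Q-2K$ solves $P(D)y+\frac12y^2=0$. It decays exponentially, by Lemma 4 and Proposition 5. Regard the equation as linear, with the integrable coefficient $y/2$. By Levinson's theorem, either the claim holds after a translation, or
$$Jy=ce^{-\kappa t}(e_{-\kappa}+o(1)),\qquad c\ne0.$$
In the second case put $y_1=y/c$, $y_2=-(D-4)y_1$ and $y_3=-(D+d-6)y_2$. All three are positive for large $t$, because $\kappa>d-4$. By (7),
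$$(D+d-4)y_3=-\tfrac12(Q+2K)y_1.$$
As long as all three are positive, the functions $e^{-4t}y_1$, $e^{(d-6)t}y_2$ and $e^{(d-4)t}y_3$ are decreasing. So they remain positive at all earlier times, and $y_3\to\infty$ as $t\to-\infty$. This contradicts the boundedness of $JQ$. ∎

We fix this translate of $Q$.

## 4. Solutions that decay at infinity

Given a matching point $\tau_0$ and a function $Z$, define $\zeta\in\mathbb C$ and $v\in\mathbb R$ by
$$J\big((2-D)Z\big)(\tau_0)=\operatorname{Re}(\zeta e_\lambda)+ve_{-\kappa}.$$
Then $(Z(\tau_0),\zeta,v)$ are linear coordinates on the Cauchy data for (6).

**Proposition 7.** *For every sufficiently negative $\tau_0$ there are $\theta\in\mathbb R$ and continuous real functions $\Gamma_1,\Gamma_2$, defined near $0\in\mathbb R^2$, with*
$$|\Gamma_1(\zeta_1,v)|\le|\zeta_1|+|v|,\qquad|\Gamma_2(\zeta_1,v)|\le\tfrac1{10}(|\zeta_1|+|v|), \tag{11}$$
*and the following property. Write $e^{-i\theta}\zeta=\zeta_1+i\zeta_2$. If*
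$$Z(\tau_0)=\Gamma_1(\zeta_1,v),\qquad\zeta_2=\Gamma_2(\zeta_1,v), \tag{12}$$
*then the solution of (6) with these data exists on $[\tau_0,\infty)$, and $Z$ and $DZ$ are bounded there.*

*Proof. Step 1: a two-parameter family.* Put $s=3(r/4)^{4/3}$, so that $D=\frac43s\partial_s$ and $\frac14e^{4\tau}=(\frac43s)^3$. Equation (6) becomes
$$Z_{ssss}+Z_s=F:=\sum_{j=0}^3c_js^{j-4}\partial_s^jZ+c_4s^{-4}(2sZ_s-3Z)^2,$$
with constants $c_j$. The vector $Y=(Z_s,Z_{ss},Z_{sss})$ satisfies $Y_s=\mathsf AY+\mathbf F$, where $\mathbf F=(0,0,F)$ and $\mathsf A$ has eigenvalues $-1$ and $e^{\pm i\pi/3}$.

Let $\Pi_-$ be the spectral projection for $-1$, and let $\Pi_+=1-\Pi_-$. On $[s_0,\infty)$ use the norm $\sup|Z|+\sup s^3|Y|$. The solutions of finite norm are exactly the finite-norm solutions of
$$Z(s)=z_1-\int_s^\infty Y_1\,ds',$$
$$Y(s)=z_2e^{s_0-s}e_{-1}+\int_{s_0}^se^{(s-s')\mathsf A}\Pi_-\mathbf F\,ds'-\int_s^\infty e^{(s-s')\mathsf A}\Pi_+\mathbf F\,ds',$$
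with parameters $(z_1,z_2)\in\mathbb R^2$.

The two matrix kernels decay exponentially. They are therefore bounded in the weight $s^3$, uniformly for $s_0\ge1$. The form of $F$ shows that the linear part of the integral operator has norm $O(1/s_0)$, and that the rest is a bounded quadratic map.

Fix $s_0$ large. Then the finite-norm real solutions of the linear equation
$$(D-2)P(D)Z+\tfrac14e^{4\tau}DZ=0 \tag{13}$$
form a two-dimensional space $E$. The implicit function theorem gives a smooth family of finite-norm solutions of (6), parametrized by small $(z_1,z_2)$ and tangent to $E$.

For any fixed $\tau_0$, sufficiently small members of this family extend back to $\tau_0$. Their Cauchy data form a smooth surface $\Sigma$ through $0$, whose tangent plane consists of the Cauchy data of $E$. It remains to locate this plane.

*Step 2: $E$ contains no nonzero solution that decays at $-\infty$.* By Levinson's theorem, (13) has a basis $Z_z\sim e^{z\tau}$ as $\tau\to-\infty$, where $z\in\{2,\lambda,\bar\lambda,-\kappa\}$. These asymptotics may be differentiated three times. Only the multiples of $Z_2$ decay.

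A power series gives $Z_2=e^{2\tau}f(e^{4\tau})$, where $f(x)=\sum f_nx^n$, $f_0=1$, and
$$4nP(4n+2)f_n=-\tfrac14(4n-2)f_{n-1}.$$
Hence $|f_n|\le(n!)^{-3}$, and $f$ is entire of order at most $1/3$.

If $Z_2\in E$, then $f(x)\to0$ along the positive axis. By the Phragmén–Lindelöf theorem, an entire function of order less than $1/2$ that is bounded on a ray is constant. This contradicts $f(0)=1$. So $Z_2\notin E$.

*Step 3: $E$ contains a solution of size $e^{-\kappa\tau}$.* Put $x=e^{4\tau}/256$, and for $c>\kappa/4$ define
$$Z^{(1)}=\frac1{2\pi i}\int_{\operatorname{Re}\nu=c}\mathcal M(\nu)x^{-\nu}\,d\nu,$$
$$\mathcal M(\nu)=\frac{\Gamma(\nu+\frac12)\,\Gamma(\nu+\frac\lambda4)\,\Gamma(\nu+\frac{\bar\lambda}4)\,\Gamma(\nu-\frac\kappa4)}{\Gamma(\nu+1)}.$$
By Stirling's formula, $\mathcal M$ decays exponentially in vertical strips. The function $Z^{(1)}$ is real.

The operator in (13) maps $x^{-\nu}$ to
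$$256\Big[\prod_z\big(\nu+\tfrac z4\big)x^{-\nu}-\nu x^{1-\nu}\Big],$$
where $z$ runs over $2,\lambda,\bar\lambda,-\kappa$. Since $(\nu+1)\mathcal M(\nu+1)=\prod_z(\nu+\frac z4)\mathcal M(\nu)$, a shift of the contour by $1$ shows that $Z^{(1)}$ solves (13).

Moving the contour to the right shows that $Z^{(1)}$ and its derivatives decay faster than any power of $x$. Thus $Z^{(1)}\in E$. The rightmost pole of $\mathcal M$ is the simple pole $\kappa/4$, and its residue is positive. Moving the contour just to the left of it gives $Z^{(1)}\sim c'e^{-\kappa\tau}$ as $\tau\to-\infty$, with $c'>0$.

*Step 4: conclusion.* Complete $Z^{(1)}$ to a basis of $E$ by a solution $Z^{(2)}$ with no $Z_{-\kappa}$ component. By Step 2,
$$Z^{(2)}=\operatorname{Re}(c''e^{\lambda\tau})+o(e^{-\mu\tau}),\qquad c''\ne0.$$
Let $\theta=\arg\big((2-\lambda)c''e^{\lambda\tau_0}\big)$. In the coordinates $(Z(\tau_0),\zeta_1,\zeta_2,v)$, suitable positive multiples of the data of $Z^{(1)}$ and $Z^{(2)}$ are
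$$\Big(\frac1{2+\kappa},0,0,1\Big)+o(1),\qquad\Big(\operatorname{Re}\frac{e^{i\theta}}{2-\lambda},1,0,0\Big)+o(1)$$
as $\tau_0\to-\infty$. Both displayed first entries have modulus less than $1/2$.

For sufficiently negative $\tau_0$, the tangent plane of $\Sigma$ is therefore a graph over $(\zeta_1,v)$ that satisfies (11) with the better constants $3/4$ and $1/20$. Hence, near $0$, the surface $\Sigma$ is a graph that satisfies (11). ∎

## 5. Solutions regular at the origin, and matching

**Proposition 8.** *There is a constant $C_1$ such that the following holds whenever $\eta=e^{4\tau_0}$ is sufficiently small. For $N\ge1$ and $|\xi|\le2$, put $\varepsilon=e^{-\mu N}$. Then (3) has a smooth radial solution $\Phi$ on $\{|y|\le e^{\tau_0}\}$ whose Cauchy data depend continuously on $(\xi,N)$ and satisfy*
$$Z(\tau_0)=\xi\varepsilon,\qquad\big|\zeta-\varepsilon e^{i(\omega N+\theta_0)}\big|+|v|\le(C_1\eta+o(1))\varepsilon \tag{14}$$
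*as $N\to\infty$. Moreover $\Phi(0)\to-\infty$ as $N\to\infty$. Both limits are uniform in $\xi$.*

*Proof.* Use the variable $t=\tau-\tau_0+N\in(-\infty,N]$, so that $e^{4\tau}=\eta e^{4(t-N)}$. We seek $W=Q+h$. The first equation of (5), with $X(N)=K+\xi\varepsilon$, gives
$$X_h(t)=K+\xi\varepsilon e^{2(t-N)}+\int_t^Ne^{2(t-t')}(Q+h-2K)(t')\,dt'.$$
The second equation becomes
$$P_0(D)h+Qh=-\tfrac12h^2+\tfrac\eta4e^{4(t-N)}(2X_h-Q-h). \tag{15}$$
Let $\rho_j(t)=\min(e^{jt},e^{-\mu t})$, and for continuous $h$ set
$$\|h\|=\sup_{t\le N}\frac{|h(t)|}{e^{4(t-N)}\rho_2(t)}.$$
The weight is at most $1$, so $\|h_1h_2\|\le\|h_1\|\|h_2\|$. The constants below are independent of $\eta$, $N$ and $\xi$.

*The linear problem.* Let $\mathcal U(t,t')$ be the propagator for $Jh$ under $P_0(D)h+Qh=0$. The function $Q$ is integrable on $(-\infty,0]$, and $Q-2K$ is integrable on $[0,\infty)$. Compare with $P_0(D)$ on the first half-line and with $P(D)$ on the second. Grönwall's inequality gives
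$$|\mathcal U(t,t')|\le C\rho_4(t)/\rho_4(t')\qquad(t\ge t').$$
Direct integration gives
$$\rho_4(t)\int_{-\infty}^te^{4t'}\frac{\rho_2(t')}{\rho_4(t')}\,dt'\le e^{4t}\rho_2(t).$$
Hence the formula $J\mathcal Gf(t)=\int_{-\infty}^t\mathcal U(t,t')(0,0,f(t'))\,dt'$ defines a right inverse $\mathcal G$ of $P_0(D)+Q$, with $\|J\mathcal Gf\|\le C\|f\|$.

*The fixed point.* Suppose $\|h\|\le1$. On $[0,N]$, the formula for $X_h$ and Lemma 6 give $|X_h-K|+|W-2K|\le Ce^{-\mu t}$. For $t\le0$ we have $|W|\le Ce^{4t}$ and
$$X_h(t)=e^{2t}\Big(X_h(0)+\int_t^0e^{-2t'}W\,dt'\Big)=O(e^{2t}).$$
Thus $|2X_h-Q-h|\le C\rho_2$. In the same way, $|X_{h_1}-X_{h_2}|\le C\rho_2\|h_1-h_2\|$.

Apply $\mathcal G$ to the right side of (15). The result has norm at most $C(\|h\|^2+\eta)$, and the map has Lipschitz constant at most $C(R+\eta)$ on the ball of radius $R\le1$. For small $\eta$ it is a contraction on a ball of radius $C'\eta$. Its fixed point satisfies $|Jh(N)|\le C\eta\varepsilon$. Together with Lemma 6, this proves (14).

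To see continuity, take a convergent sequence of parameters and view the solutions as functions of $\tau$. By Arzelà–Ascoli and dominated convergence, every subsequence has a further subsequence that converges locally in $C^2$ to a fixed point for the limiting parameters. That fixed point lies in the contraction ball and is therefore unique.

*The origin.* We have $X=O(r^2)$ and $W=O(r^4)$, so $\Phi$ is bounded and $\nabla\Phi=O(r)$. Cutting off a test function at radius $\delta$ produces an error $O(\delta^{d-4})$. So (3) holds across the origin in distributions, and $\Phi$ is smooth by elliptic regularity. Finally,
$$-e^{2(\tau_0-N)}\Phi(0)=e^{-2N}(K+\xi\varepsilon)+\int_{-\infty}^Ne^{-2t}(Q+h)\,dt\longrightarrow\int_{\mathbb R}e^{-2t}Q\,dt>0,$$
because $|h|\le e^{4(t-N)}$. Hence $\Phi(0)\to-\infty$. ∎

**Proof of Theorem 2.** Fix $\tau_0$ so negative that Propositions 7 and 8 apply and $C_1\eta\le1/20$. For a large integer $n$, consider the rectangle
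$$|\xi|\le2,\qquad|\omega N+\theta_0-\theta-2\pi n|\le\pi/2.$$
On it the error in (14) is at most $\varepsilon/10$, so $|\zeta_1|+|v|\le1.1\,\varepsilon$. For large $n$ the functions
$$F_1=\xi\varepsilon-\Gamma_1(\zeta_1,v),\qquad F_2=\zeta_2-\Gamma_2(\zeta_1,v)$$
are therefore defined and continuous on the rectangle.

By (11), $F_1$ has the sign of $\xi$ when $\xi=\pm2$. On the two other sides we have $\zeta_2\ge0.9\,\varepsilon$ and $\zeta_2\le-0.9\,\varepsilon$, respectively, while $|\Gamma_2|\le0.11\,\varepsilon$. By the Poincaré–Miranda theorem, (12) holds at some point of the rectangle.

The corresponding solution $\Phi_n$ is smooth on $\mathbb R^d$, and $\Phi_n(0)\to-\infty$. The boundedness of $Z$ and $DZ$ gives (4) for $j=0,1$.

For larger $j$, consider $S=(-t)^{-1/2}\Phi_n(x/(-t)^{1/4})$. It solves $\partial_tS+\Delta^2S=-\frac12|\nabla S|^2$, and $S$ and $\nabla S$ are bounded on $\{\frac12<|x|<2\}\times(-2,0)$. Interior parabolic estimates bound every $\nabla^jS$ on $\{|x|=1\}\times[-1,0)$. These bounds give (4). ∎

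## 6. From a profile to the full equation

We now prove Theorem 3. Only (3) and (4) are used, and letters from Sections 2–5 are reused freely.

Shift time so that the solution starts at $-T$, with $T\le1$, and blows up at $0$. Put $\ell=(-t)^{1/4}$ and $S=\ell^{-2}\Phi(x/\ell)$. Then
$$\partial_tS+\Delta^2S+\tfrac12|\nabla S|^2=0,\qquad|\nabla^jS|\le C_j(|x|+\ell)^{-2-j}. \tag{16}$$
We regard functions on the torus as periodic functions on $\mathbb R^d$.

The kernel of $e^{-\tau\Delta^2}$ is $k_\tau=\tau^{-d/4}k_1(\cdot/\tau^{1/4})$, where $k_1$ is a Schwartz function. Hence
$$\|\nabla^jk_\tau\|_{L^1}\le C\tau^{-j/4},\qquad\|\nabla^jk_\tau\|_{L^1(|x|>R)}\le C\tau^{-j/4}(\tau/R^4)^2. \tag{17}$$

For $\gamma\in(0,\frac12)$ define
$$\|v\|_{\mathcal X}=\sup_{-T\le t<0}\sum_{j=0}^3\ell^{\gamma+j}\|\nabla^jv(t)\|_\infty,\qquad\|F\|_{\mathcal Y}=\sup_{-T\le t<0}\ell^{\gamma+4}\|F(t)\|_\infty.$$
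Elements of $\mathcal X$ and $\mathcal Y$ are continuous in time with values in $BUC^3$ and $BUC$, respectively, where $BUC$ means bounded and uniformly continuous. For $j\le3$,
$$\int_{-\infty}^t(t-t')^{-j/4}|t'|^{-1-\gamma/4}\,dt'=C\ell^{-\gamma-j}.$$
So the Duhamel operator $\mathcal DF(t)=\int_{-T}^te^{-(t-t')\Delta^2}F(t')\,dt'$ is bounded from $\mathcal Y$ to $\mathcal X$, uniformly in $T$.

### 6.1. The linearized equation

Let $C_0^j$ denote the $C^j$ functions on $\mathbb R^d$ that tend to zero at infinity together with their derivatives up to order $j$.

**Lemma 9.** *There are $\gamma\in(0,\frac12)$, a finite-dimensional space $\mathcal V\subset C_c^\infty(\mathbb R^d)$ and a constant $C$, all independent of $T$, with the following property. For each $F\in\mathcal Y$ with values in $C_0^0$, the equation*
$$\partial_tv+\Delta^2v+\nabla S\cdot\nabla v=F\quad\text{on }\mathbb R^d\times[-T,0) \tag{18}$$
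*has a solution $v=\mathcal SF$, linear in $F$, such that*
$$v(x,-T)=T^{-\gamma/4}g(x/T^{1/4}),\qquad g\in\mathcal V,\qquad\|g\|_{C^3}+\|v\|_{\mathcal X}\le C\|F\|_{\mathcal Y}.$$

*Proof.* By scaling we may take $T=1$. By (17), equation (18) is well posed in $C_0^3$ on compact subintervals of $[-1,0)$.

For $g\in C_0^3$, let $v$ solve (18) with $F=0$ and $v(-1)=g$. Define
$$Mg=v(\cdot/2,-1/16).$$
Let $M_0$ be the same operator with the term $\nabla S\cdot\nabla v$ omitted. Then $M_0^ng=(e^{-(1-16^{-n})\Delta^2}g)(2^{-n}\cdot)$. So $M_0$ has bounded powers, and its spectral radius is at most $1$.

The operator $M-M_0$ is compact. Indeed, for $\|g\|_{C^3}\le1$ and $-1\le t\le-1/16$, the functions $\nabla S\cdot\nabla v(t)$ are bounded in $C^1$ and are uniformly $O((1+|x|)^{-3})$. They form a precompact subset of $C_0^0$. The Duhamel integral with its last time interval of length $\delta$ removed therefore ranges in a compact subset of $C_0^3$. The removed part has norm $O(\delta^{1/4})$.

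By the analytic Fredholm theorem, the spectrum of $M$ in $\{|z|>1\}$ consists of isolated eigenvalues of finite algebraic multiplicity. Choose $\gamma\in(0,\frac12)$ so that the circle $|z|=2^\gamma$ avoids the spectrum. Let $\Pi$ be the Riesz projection for the spectrum outside this circle. It is real and has finite rank. Since $C_c^\infty$ is dense in $C_0^3$, some finite-dimensional space $\mathcal V\subset C_c^\infty$ is mapped by $\Pi$ isomorphically onto $\operatorname{Ran}\Pi$.

Now let $v$ solve (18), and put $v_n=v(2^{-n}\cdot,-16^{-n})$. By the self-similarity of $S$,
$$v_{n+1}=Mv_n+f_n,\qquad\|f_n\|_{C^3}\le C2^{n\gamma}\|F\|_{\mathcal Y},$$
where $f_n$ depends only on $F$, and linearly. Choose $v_0=g\in\mathcal V$ with
$$\Pi g=-\sum_{i\ge0}M^{-i-1}\Pi f_i,$$
the inverse being taken on $\operatorname{Ran}\Pi$. Then
$$v_n=M^n(1-\Pi)g+\sum_{i<n}M^{n-1-i}(1-\Pi)f_i-\sum_{i\ge n}M^{n-1-i}\Pi f_i.$$
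The spectral gap at radius $2^\gamma$ gives $\|v_n\|_{C^3}\le C2^{n\gamma}\|F\|_{\mathcal Y}$ for all $n\ge0$. Well-posedness on $[-1,-1/16]$, rescaled to each interval $[-16^{-n},-16^{-n-1}]$, gives the bound in $\mathcal X$. ∎

### 6.2. The nonlinear construction

Fix a smooth function $\chi_1$ supported in the unit ball and equal to $1$ on $\{|x|\le\frac12\}$. Let $\chi=\chi_1(\cdot/\delta)$, where $\delta<\min(1,\epsilon)$, and also $\delta<L/2$ on the torus. Functions supported in $\{|x|<\delta\}$ are regarded as functions on $\Omega$. We seek
$$\phi=\chi(S+v)+w,$$
with $v$ defined on $\mathbb R^d$ and $w$ defined on $\Omega$.

Put $\mathcal R=(S+v)\nabla\chi+\chi\nabla v+\nabla w$, so that $\nabla\phi=\chi\nabla S+\mathcal R$. Expanding and using (16), we find that $\phi$ solves (1) provided
$$\partial_tv+\Delta^2v+\nabla S\cdot\nabla v=-\nabla S\cdot\nabla w\quad\text{on }\mathbb R^d,$$
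$$\partial_tw+\Delta^2w=\mathcal N(v,w)\quad\text{on }\Omega,$$
where
$$\begin{aligned}\mathcal N(v,w)={}&-\Delta\phi-\tfrac12|\mathcal R|^2-[\Delta^2,\chi](S+v)\\&+\chi(1-\chi)\big(\tfrac12|\nabla S|^2+\nabla S\cdot\nabla v\big)-\chi(S+v)\nabla S\cdot\nabla\chi.\end{aligned}$$

By (16), $\nabla S\cdot\nabla w$ takes values in $C_0^0$, and $\|\nabla S\cdot\nabla w\|_{\mathcal Y}\le C\|w\|_{\mathcal X}$. We solve the first equation by
$$v[w]=-\mathcal S(\nabla S\cdot\nabla w),\qquad\|v[w]\|_{\mathcal X}\le C\|w\|_{\mathcal X}.$$
It remains to solve
$$w=e^{-(t+T)\Delta^2}\psi+\mathcal D\,\mathcal N(v[w],w). \tag{19}$$

Let $\|w\|_{\mathcal X}\le1$. Constants may now depend on $\delta$, but not on $T$. We have
$$|\Delta\phi|\le C\ell^{-4},\qquad|\mathcal R|^2\le C\ell^{-2-2\gamma}.$$
The other terms of $\mathcal N$ are supported in $\{\delta/2\le|x|\le\delta\}$, where $S$ and its derivatives are bounded. They contain at most three derivatives of $v$, so they are $O(\ell^{-3-\gamma})$. Hence $|\mathcal N|\le C\ell^{-4}$, which gives
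$$\|\mathcal N\|_{\mathcal Y}\le CT^{\gamma/4}.$$
The expression $\mathcal N(v[w],w)$ is a sum of constant, linear and quadratic terms in $w$. The same estimates therefore bound its Lipschitz constant on the unit ball by $CT^{\gamma/4}$. Also
$$\|e^{-(t+T)\Delta^2}\psi\|_{\mathcal X}\le CT^{\gamma/4}\|\psi\|_{C^3}.$$
For all small $T$, the contraction principle gives a real solution $w$ of (19) in the unit ball of $\mathcal X$.

The resulting $\phi\in C([-T,0);BUC^3)$ solves (1) in distributions. Its initial value is $\psi+f$, where
$$f=\chi S(\cdot,-T)+T^{-\gamma/4}\chi\,g(\cdot/T^{1/4})\in C_c^\infty(\{|x|<\delta\}),$$
and $g$ lies in a fixed bounded subset of $\mathcal V$. Bounded distributional solutions of the biharmonic heat equation obey Duhamel's formula. So $\phi$ is the mild solution with this smooth datum, and is smooth.

### 6.3. Smallness of the perturbation

By (16), $|\nabla^j(\chi S)|\le C_j|x|^{-2-j}$, uniformly in $\delta$ and $t$. Decompose $\chi S$ smoothly into dyadic annuli. The piece at radius $r\lesssim\delta$ has $H^\sigma$ norm $O(r^{d/2-2-\sigma})$. Summing,
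$$\|\chi S(\cdot,-T)\|_{H^\sigma}\le C\delta^{d/2-2-\sigma},$$
with $C$ independent of $\delta$ and $T$.

For small $T$, the cutoff equals $1$ on the support of $g(\cdot/T^{1/4})$. Since $\mathcal V$ is finite-dimensional, the second term of $f$ has $H^\sigma$ norm $O(T^{(d/2-\gamma-\sigma)/4})$. Choosing first $\delta$ and then $T$ small gives $\|f\|_{H^\sigma}<\epsilon$.

### 6.4. The pointwise estimate

The error $e=\phi-\chi S=\chi v+w$ belongs to $\mathcal X$. It satisfies $\partial_te+\Delta^2e=F$, where
$$F=-\Delta(\chi S)-\Delta e-\nabla(\chi S)\cdot\nabla e-\tfrac12|\nabla e|^2+O(1).$$
Let $\varrho(x)$ be the minimum of $1$ and the distance from $x$ to $0$ in $\Omega$. By (16) and the bound on $\|e\|_{\mathcal X}$,
$$|F|\le C\ell^{-2-2\gamma}(\varrho+\ell)^{\gamma-2}. \tag{20}$$

Fix $(x,t)$ and $j\in\{0,1\}$, and put $R=\min(\varrho(x),T^{1/4})$. We claim that
$$|\nabla^je(x,t)|\le C(R+\ell)^{-\gamma-j}. \tag{21}$$
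If $R\le\ell$, this follows from $e\in\mathcal X$.

If $R>\ell$, apply Duhamel's formula from time $-R^4$. The initial term is $O(R^{-\gamma-j})$. In the integral term write $\tau=t-t'$, and note that $\tau\le|t'|$. By (17) and (20), points within distance $R/2$ of $x$ contribute at most
$$CR^{\gamma-2}\int_0^{R^4}\tau^{-j/4-(1+\gamma)/2}\,d\tau\le CR^{-\gamma-j}.$$
The integral converges because $\gamma<\frac12$. The remaining points contribute at most
$$C\int_0^{R^4}\tau^{-j/4}(\tau/R^4)^2\,\tau^{-1-\gamma/4}\,d\tau\le CR^{-\gamma-j}.$$
This proves (21), and hence the estimate in Theorem 3, with a constant that may depend on $T$.

Since $\Phi$ is nonconstant and $\gamma<2$, we conclude that $\|\phi\|_\infty\asymp\ell^{-2}$ and $\|\nabla\phi\|_\infty\asymp\ell^{-3}$ as $\ell\to0$. Both $\phi$ and $\nabla\phi$ stay bounded outside every neighbourhood of the origin. This completes the proofs of Theorems 3 and 1. ∎
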